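# The effective laws of all-dielectric metamaterials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all local permittivities and permeabilities, as functions of position and frequency, that are limits of non-magnetic dielectrics in the three-dimensional Maxwell system. They are exactly the pairs of matrix Stieltjes functions satisfying three inequalities. In the isotropic case these read $\varepsilon_\infty\ge1$, $\mu(0)\le1$ and $(1+\varepsilon_\infty)\mu_\infty\ge2$. Every such pair is a limit of finite clusters of balls of a single lossless dielectric in vacuum. At finitely many real frequencies there is no constraint: these clusters reproduce the Green operator of arbitrary real symmetric tensor fields, whenever that operator exists. In particular, they produce a negative refractive index.

## 1. Introduction

Ammari, Li and Zou [1] proved that a small non-magnetic body of permittivity $1+\tau$, $\tau\gg1$, acts near resonance as a magnetic dipole. They close by proposing to design all-dielectric metamaterials from such bodies. We answer the question behind that programme: **which materials can be made this way?**

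### Previous results

* Bouchitté, Bourel and Felbacq [2] homogenized periodic, lossy, high-index inclusions. They obtained a resonant permeability and a positive, frequency-independent permittivity. Cao, Ghandriche and Sini [3] treated dilute clusters, obtaining a permeability of either sign and an unchanged permittivity.
* Lamacz and Schweizer [4] derived a negative index from metallic split rings and wires. Recent work [5] approaches double negativity through dielectric–plasmonic dimers. All-dielectric negative refraction has been observed [6], but I know of no derivation of it for the three-dimensional Maxwell system.
* Milton [7], building on [8, 9], showed that every pair of constant real symmetric tensors can be approximately realized at one frequency. He laminates metamaterials made of highly conducting rods and rings.
* Camar-Eddine and Seppecher [10] determined the closures of the diffusion and elasticity functionals. I know of no corresponding result for frequency-dependent Maxwell laws.

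### Setting

Put $z=-\omega^2$. Write $M[e]=Me\cdot e$, and let $\langle\cdot,\cdot\rangle$ be the bilinear $L^2$ pairing.

A *medium* is a pair $m=(\varepsilon,\nu)$ of real symmetric $3\times3$ matrix functions of $(x,z)\in\mathbb R^3\times(0,\infty)$. They are measurable in $x$, continuous in $z$, and, for each $z$, bounded and uniformly positive definite. The permeability is $\mu=\nu^{-1}$. A *law* is a medium independent of $x$. On $V=H(\operatorname{curl};\mathbb R^3)$ put
$$a_z(u,v)=\int\nu\operatorname{curl}u\cdot\operatorname{curl}v+z\,\varepsilon u\cdot v,\qquad a_z(u)=a_z(u,u),$$
and let $R(z):V'\to V$ be the solution operator.

We write $m_n\to m$ if $R_n(z)f\rightharpoonup R(z)f$ in $L^2$ for all $f\in L^2$ and $z>0$. Thus, as in [2], the macroscopic fields $E$ and $B$ are the weak limits of the microscopic ones. Lemma 3 extends this convergence to all frequencies with $\operatorname{Im}\omega>0$.

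A *dielectric* has $\nu=I$ and $\varepsilon=\varepsilon(x)\ge I$. A *cluster of contrast $\tau>0$* is a dielectric $\varepsilon=(1+\tau1_D)I$, where $D$ is a finite union of balls with disjoint closures.

A matrix function is *Stieltjes* if
$$F(z)=F_\infty+\int_{[0,\infty)}\frac{d\Sigma(t)}{t+z},$$
where the matrix $F_\infty$ and the measure $\Sigma$ are real symmetric and nonnegative. This is the Kramers–Kronig representation of a passive reciprocal response. It allows absorption.

For $P\ge0$ and any orthonormal basis $(e_i)$, define the symmetric matrix $\Phi(P)$ by
$$\Phi(P)[b]=\min\Big\{\sum_{i=1}^3P[A_i]:\ A_i\in\mathbb R^3,\ \sum_{i=1}^3e_i\times A_i=b\Big\}.\tag{1}$$
This does not depend on the basis. For $P=\operatorname{diag}(p_1,p_2,p_3)$, with the convention $0/0=0$,
$$\Phi(P)=\operatorname{diag}\Big(\frac{p_2p_3}{p_2+p_3},\frac{p_1p_3}{p_1+p_3},\frac{p_1p_2}{p_1+p_2}\Big).$$
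Hence $\Phi$ is superadditive, $\Phi(pI)=pI/2$, and $\Phi(P)^{-1}=\operatorname{tr}(P^{-1})I-P^{-1}$ for $P>0$.

### Results

Let $\Omega\subset\mathbb R^3$ be bounded and open.

**Theorem A.** *For a medium $m$ equal to vacuum outside $\Omega$, the following are equivalent.*

(a) *$m$ is a limit of dielectrics.*

(b) *There are clusters $D_\tau\subset\Omega$ of contrast $\tau$ that converge to $m$ as $\tau\to\infty$.*

(c) *For almost every $x$, the functions $\varepsilon(x,\cdot)$ and $\mu(x,\cdot)$ are Stieltjes, and*
$$\varepsilon_\infty\ge I,\qquad \mu(0+)\le I,\qquad \mu_\infty\ge\big(I+\Phi(\varepsilon_\infty-I)\big)^{-1}.\tag{2}$$

No periodicity, scale separation or bound on the contrast is assumed in (a). We call media satisfying (c) *admissible*.

**Theorem B.** *Let $0<\omega_1<\dots<\omega_J$. Let $\varepsilon^j,\nu^j$ be bounded measurable real symmetric matrix fields of any signature, equal to $I$ outside $\Omega$. Assume that*
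$$L_ju:=\operatorname{curl}\nu^j\operatorname{curl}u-\omega_j^2\varepsilon^ju=f$$
*has an outgoing solution $G_jf\in H_{\rm loc}(\operatorname{curl})$ for every $f\in C_c^\infty$.*

*Then there are clusters $D_n\subset\lambda_n\Omega$, with $\lambda_n\le1$ and $\lambda_n\to1$, whose outgoing solution operators at the frequencies $\omega_j$ satisfy*
$$G_{n,j}f\to G_jf\quad\text{in }\mathcal D'(\mathbb R^3)\qquad\text{for all }f\in C_c^\infty\text{ and all }j.$$
*For each incident plane wave of frequency $\omega_j$, the total fields converge in $\mathcal D'(\mathbb R^3)$ and locally uniformly outside $\overline\Omega$. The scattering amplitudes converge uniformly.*

These theorems have three consequences.

**Negative index.** Theorem B applies to a ball with any constants $\varepsilon,\mu<0$, including $\varepsilon=\mu=-1$. The hypothesis is checked at the end of §5. No loss is added to the dielectric.

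**Metals give no further laws.** By Theorem A and Lemma 2, a medium that is a limit of admissible media is admissible. Ohmic conductors $\varepsilon=1+\sigma/\sqrt z$ and Drude metals $\varepsilon=1+\omega_p^2/(z+\gamma\sqrt z)$, with $\mu=1$, are admissible. So allowing them as constituents does not enlarge the class (c).

**A sharp bandwidth bound.** Consider an isotropic admissible law, with $\mu=\mu_\infty+\int d\Lambda(t)/(t-\omega^2)$. Suppose that $\Lambda$ has no mass in $(\omega_-^2,\omega_+^2)$ and that $\mu<0$ for $\omega_-<\omega<\omega_+$. Then
$$\omega_+^2/\omega_-^2\le(1+\varepsilon_\infty)/2 .$$
Indeed $\int d\Lambda/t\le1-\mu_\infty$, so on the band $0>\mu_\infty-(1-\mu_\infty)\omega_-^2/(\omega^2-\omega_-^2)$. Thus $\mu_\infty\omega^2<\omega_-^2$, and (2) applies. Equality holds for the admissible law $\mu=1+F\omega^2/(\omega_-^2-\omega^2)$ with $F=(\varepsilon_\infty-1)/(\varepsilon_\infty+1)$.

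The constructions use several scales and unbounded contrast, and we give no rates. Nonlocal and bianisotropic limits are not classified.

### Sources of the ideas

Building a closure by iterated limits follows [10], and laminating resonant materials follows [7]. Thin wires go back to [11]. They generally give nonlocal laws [12], and the idea of suppressing this by added capacitance is from [13]. Our shells combine thin resonators as in [14] with Hashin–Shtrikman coated spheres. For conventional composites with perfectly conducting inclusions, the isotropic form of the last inequality in (2) is a limiting case of the phase-interchange inequality [15]. Here it has to be proved for arbitrary sequences of dielectrics.

## 2. Preliminaries

A function is Stieltjes exactly when it is nonnegative on $(0,\infty)$ and extends holomorphically to $\mathbb C\setminus(-\infty,0]$ with $\operatorname{Im}F\le0$ for $\operatorname{Im}z>0$. Finite pointwise limits of Stieltjes functions are Stieltjes. See [16, Chapters 2 and 7]; the matrix statements follow by polarization. Convergence at rational points suffices, since $F(z')\le F(z)\le(z'/z)F(z')$ for $z\le z'$. Moreover,
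$$F\text{ Stieltjes and positive definite}\ \Longrightarrow\ (zF)^{-1}\text{ Stieltjes}.\tag{3}$$
Indeed, $\operatorname{Re}(\sqrt zF)>0$ gives invertibility, and $\operatorname{Im}(zF)\ge0$ in the upper half-plane.

By (3), $\mu$ is Stieltjes if and only if $\nu/z$ is. Hence the admissible laws are exactly
$$\varepsilon=I+P+\int\frac{d\Sigma(t)}{t+z},\qquad \nu=I+N(z),\qquad N(z)=\int\frac{z\,d\Theta(t)}{t+z},\tag{4}$$
with $P,\Sigma,\Theta\ge0$ and $N(\infty)\le\Phi(P)$.

The next lemma is the usual $\Gamma$-convergence criterion.

**Lemma 1.** *Fix $z>0$ and let $\varepsilon_n,\nu_n\ge I$. Then $R_nf\rightharpoonup Rf$ for all $f\in L^2$ if and only if both of the following hold.*

(L) *If $v_n\rightharpoonup v$ in $V$, then $\liminf a_n(v_n)\ge a(v)$.*

(U) *Each $u\in C_c^\infty$ has a recovery sequence: $u_n\rightharpoonup u$ in $V$ and $a_n(u_n)\to a(u)$.*

*In that case every $u\in V$ has a recovery sequence.*

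*Proof.* We have $\langle R_nf,f\rangle=\max_v\,(2\langle f,v\rangle-a_n(v))$, and the maximizers are bounded in $V$. So (L) and (U) give convergence of these maxima, and we polarize.

Conversely, the operators $R_n:V'\to V$ are uniformly bounded. By density, $R_nf\rightharpoonup Rf$ in $V$ for all $f\in V'$. Given $u\in V$, put $f=R^{-1}u$ and $u_n=R_nf$. Then $a_n(u_n)=\langle f,u_n\rangle\to a(u)$. If $v_n\rightharpoonup u$, then $a_n(v_n)\ge2\langle f,v_n\rangle-a_n(u_n)\to a(u)$. ∎

**Lemma 2.** (i) *Convergence is metrizable on a sequentially closed class of media containing all dielectrics. In particular, a limit of limits of a family of dielectrics is a limit of that family.*

(ii) *Suppose that, for each $z$, the coefficients $\varepsilon_n,\nu_n\ge I$ are uniformly bounded and converge locally in measure to $\varepsilon,\nu$. Then $m_n\to m$.*

*Proof.* Dielectrics satisfy $0\le R(z)\le1/z$ and $(z/z')R(z)\le R(z')\le R(z)$ on $L^2$, for $z\le z'$. These inequalities pass to limits. Under them, convergence is determined by countably many numbers $\langle R(z)f,f\rangle$. This proves (i). For (ii), pass to the limit in the weak formulation. ∎

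**Lemma 3.** *If admissible media $m_n$ converge to an admissible $m$, then $R_n(z)f\rightharpoonup R(z)f$ for all $f\in L^2$ and $z\in\mathbb C\setminus(-\infty,0]$.*

*Proof.* Write $z=s^2$ with $\operatorname{Re}s>0$. By (4),
$$\operatorname{Re}\big(s^{-1}a_z(u,\bar u)\big)\ge\operatorname{Re}(s^{-1})\|\operatorname{curl}u\|^2+\operatorname{Re}s\,\|u\|^2 .$$
So the resolvents exist, are holomorphic, and satisfy $\|R(z)\|_{L^2\to L^2}\le(|s|\operatorname{Re}s)^{-1}$. Apply Vitali's theorem. ∎

## 3. Necessity in Theorem A

Clearly (b) implies (a). We prove that (a) implies (c). Let dielectrics $\varepsilon_n$ converge to $m$.

For $\varphi\in C_c^\infty$ and unit vectors $e,\xi$, we use the test fields
$$u_k=k^{-1}\nabla\big(\varphi\sin(ke\cdot x)\big),\qquad u_k'=k^{-1}\varphi\sin(k\xi\cdot x)\,e.$$
Here $\operatorname{curl}u_k=0$ and $u_k'\to0$ in $L^2$. For every bounded matrix field $M$,
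$$\int M[u_k]\to\tfrac12\int\varphi^2M[e],\qquad\int M[\operatorname{curl}u_k']\to\tfrac12\int\varphi^2M[\xi\times e].\tag{5}$$

**Step 1: the Stieltjes property.** Let $(f_i)$ be a real orthonormal basis of $L^2$. The positive definite matrix $F_p(z)=(\langle R(z)f_i,f_j\rangle)_{i,j\le p}$ is Stieltjes, because the corresponding matrices for dielectrics are Stieltjes by the spectral theorem. For $u\in V$ put $\hat u=(\langle u,f_i\rangle)_{i\le p}$. As $p\to\infty$,
$$F_p(z)^{-1}[\hat u]=a_z(u)-\min_{f\in\operatorname{span}(f_1,\dots,f_p)}a_z\big(u-R(z)f\big)\longrightarrow a_z(u).$$
By (3), $a_z(u)/z$ is Stieltjes. Recovery sequences also give $a_z(u)\ge\|\operatorname{curl}u\|^2+z\|u\|^2$.

Apply (5), and concentrate $\varphi^2$ at a common Lebesgue point of the coefficients for rational $z$. For almost every $x$, we find that $\varepsilon(x,z)$ and $\nu(x,z)/z$ are Stieltjes, and that $\varepsilon,\nu\ge I$. In particular, $\varepsilon$ decreases and $\nu$ increases with $z$. Only the last inequality in (2) remains.

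**Step 2: $\nu_\infty$ is bounded.** Let $\psi\in C_c^\infty$, and let $v_n$ be a recovery sequence for $\nabla\psi$. Put $\sigma_k=k^{-1}\sin(k\xi\cdot x)$. Then
$$a_{n,z}(\sigma_kv_n)\le(2k^{-2}+2/z)\,a_{n,z}(v_n).$$
Use (L) and let $k\to\infty$. This gives $\int\nu[\xi\times\nabla\psi]\le4\int\varepsilon[\nabla\psi]$. By (5), $\nu[\xi\times e]\le4\varepsilon[e]$ almost everywhere. Hence $\nu_\infty=\lim_{z\to\infty}\nu$ satisfies $|\nu_\infty(x)|\le4|\varepsilon(x,1)|$.

**Step 3: blow-up.** By a change of variables, the medium $m^\rho(x,z)=m(x_0+\rho x,z/\rho^2)$ is also a limit of dielectrics. Let $x_0$ be a Lebesgue point of $\varepsilon(\cdot,k)$ and $\nu(\cdot,k)$ for all $k\in\mathbb N\cup\{\infty\}$. When $\rho^2\le z/k$,
$$\varepsilon_\infty(x_0+\rho x)\le\varepsilon^\rho(x,z)\le\varepsilon(x_0+\rho x,k),$$
and the reverse inequalities hold for $\nu$. Let $\rho\to0$ and then $k\to\infty$. By Lemma 2, the constant, $z$-independent medium $(\varepsilon_\infty(x_0),\nu_\infty(x_0))$ is a limit of dielectrics on $\mathbb R^3$.

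**Step 4: the constant case.** Suppose that dielectrics $\varepsilon_n$ converge to a constant, $z$-independent medium $(I+P,I+N)$. We show that $N\le\Phi(P)$. Put
$$\mathcal B_n(v)=\|\operatorname{curl}v\|^2,\quad\mathcal E_n(v)=\int\varepsilon_n[v],\quad\mathcal B(v)=\int(I+N)[\operatorname{curl}v],\quad\mathcal E(v)=\int(I+P)[v].$$
Call a sequence $v_n\rightharpoonup v$ in $V$ *tame* if $\mathcal E_n(v_n)$ is bounded. Multiplication by a test function preserves tameness. Letting $z\to0$ and $z\to\infty$ in (L) gives, for tame sequences,
$$\liminf\mathcal B_n(v_n)\ge\mathcal B(v),\qquad\liminf\mathcal E_n(v_n)\ge\mathcal E(v).\tag{6}$$

From now on, recovery sequences are taken at $z=1$. By (6), they satisfy both $\mathcal B_n(u_n)\to\mathcal B(u)$ and $\mathcal E_n(u_n)\to\mathcal E(u)$. Apply (6) to $u_n+sv_n$ and let $s\to0\pm$. This gives $\mathcal E_n(u_n,v_n)\to\mathcal E(u,v)$ for every tame $v_n$. Consequently, for finitely many recovery sequences $u_n^\alpha$ and test functions $\varphi_\alpha$,
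$$\mathcal E_n\Big(\sum\varphi_\alpha u_n^\alpha\Big)\to\mathcal E\Big(\sum\varphi_\alpha u^\alpha\Big).\tag{7}$$

Let $\chi\in C_c^\infty$ equal $1$ on the unit ball $\mathbb B$. Let $E_n^i$ and $E_n^{ij}$ be recovery sequences for $\nabla(\chi x_i)$ and $\nabla(\chi x_ix_j)$. Their curls tend to zero in $L^2$. Put
$$Z_n^{ij}=x_iE_n^j+x_jE_n^i-E_n^{ij}.$$
By (7), $Z_n^{ij}\to0$ strongly in $L^2_{\rm loc}(\mathbb B)$. On the other hand,
$$\operatorname{curl}Z_n^{ij}=e_i\times E_n^j+e_j\times E_n^i+o(1)\quad\text{in }L^2(\mathbb B).$$

Fix $u\in C_c^\infty(\mathbb B)$. Let $A_i(x)=\sum_jA_{ij}(x)e_j$ be the minimizer of least norm in (1) for $b=\operatorname{curl}u(x)$. It is linear in $b$, so $A_{ij}\in C_c^\infty(\mathbb B)$. The constraint in (1) says that $S_{ij}=A_{ij}-\partial_iu_j$ is symmetric. The sequence
$$v_n=\sum_ju_jE_n^j+\tfrac12\sum_{i,j}S_{ij}Z_n^{ij}$$
is tame and converges weakly to $u$. Moreover,
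$$\operatorname{curl}v_n=\operatorname{curl}u+\sum_ie_i\times W_n^i+o(1),\qquad W_n^i=\sum_jA_{ij}(E_n^j-e_j)\rightharpoonup0 .$$
By (7) and $\varepsilon_n\ge I$, we have $\limsup\|W_n^i\|^2\le\int P[A_i]$. Now use the identity
$$\Big|\sum_ie_i\times W^i\Big|^2=\sum_i|W^i|^2-\Big(\sum_ie_i\cdot W^i\Big)^2+\sum_{i,j}(e_i\times e_j)\cdot(W^i\times W^j).$$
The fields $W_n^i$ have a common compact support and bounded curls. So $\int W_n^i\times W_n^j\to0$ by the div–curl lemma. With (6), we obtain
$$\int N[\operatorname{curl}u]\le\sum_i\int P[A_i]=\int\Phi(P)[\operatorname{curl}u].$$
By (5), $N\le\Phi(P)$. This proves (c). ∎

## 4. Sufficiency in Theorem A

In this section all media satisfy $\varepsilon,\nu\ge I$.

### 4.1 Available laws

For a set $\mathcal F$ of laws, an *$\mathcal F$-medium* is a medium that is vacuum outside $\Omega$ and takes finitely many values from $\mathcal F$ inside. Let $\mathcal F_0=\{(\kappa I,I):\kappa\ge1\text{ constant}\}$. Let $\mathcal C$ be the set of limits of $\mathcal F_0$-media. It is closed by Lemma 2. Call a set $\mathcal F\supset\mathcal F_0$ *available* if all $\mathcal F$-media lie in $\mathcal C$.

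Say that $\mathcal F$ *generates* a law $\ell$ if the following holds for all cubes $U$ of some fixed orientation. Every medium equal to $\ell$ on $U$ is a limit of media that are unchanged off $U$ and take finitely many values from $\mathcal F$ on $U$.

Adding generated laws to an available set keeps it available. Indeed, by Lemma 2 it suffices to treat media in which the new laws occupy finitely many disjoint cubes of the right orientations. One then argues by induction on the number of cubes.

The union of a chain of available sets is available. So we may fix a maximal available set $\mathcal A$. **It contains every law that it generates.** By Lemma 2(ii), it is closed under pointwise limits of laws. We shall show that it contains all admissible laws.

### 4.2 An electric oscillator

**Lemma 4.** *If $(\varepsilon,\nu)\in\mathcal A$, $c,t>0$ and $|\xi|=1$, then $\big(\varepsilon+\frac c{t+z}\,\xi\otimes\xi,\ \nu\big)\in\mathcal A$.*

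*Proof.* Take $\xi=e_3$ and $U=(0,s)^3$. Divide the base into squares of side $h=s/n$. In each column, let $y$ be the horizontal displacement from the axis, and put $\rho=|y|$. Set
$$r=h^2\exp\big(-2\pi/(ch^2)\big).$$
Fill $U$ as follows:

* the cores $\rho<r$ with the dielectric of permittivity $ch^2/(\pi tr^2)$;
* the sleeves $r<\rho<h^2$ with the dielectric of permittivity $1/h$;
* the rest with the law $(\varepsilon,\nu)$.

The cores and sleeves form a set $T_n$ of measure $O(h^2)$. Let $a^0$ be the form with $(\varepsilon,\nu)$ on all of $U$. For fixed $z$, we verify (U) and (L) with
$$a(u)=a^0(u)+\frac{cz}{t+z}\int_Uu_3^2 .$$

*(U).* Let $w$ equal $1$ for $\rho<r$, equal $\log(h^2/\rho)/\log(h^2/r)$ for $r<\rho<h^2$, and vanish elsewhere. On each square, $\int|\nabla w|^2=ch^2$. Let $\chi=\min(1,(2-\rho/r)_+)$, regarded as a function of $(x_1,x_2)$ that vanishes outside the base. With $\beta=z/(t+z)$, put
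$$u_n=u-\beta1_Uw\,u_3e_3-\nabla(\chi\,y\cdot u).$$
This field lies in $V$, because the second term has only normal jumps. Both corrections are uniformly bounded, and their supports have measure tending to zero. In the cores, $u_n=(1-\beta)u_3e_3+O(r)$. The electric energy in the sleeves is $O(h)$. Finally, $\operatorname{curl}u_n=\operatorname{curl}u-\beta1_U\nabla(wu_3)\times e_3$. Hence $u_n\rightharpoonup u$ and
$$a_n(u_n)\to a^0(u)+\Big(c\beta^2+\frac{cz}t(1-\beta)^2\Big)\int_Uu_3^2=a(u).$$

*(L).* Let $v_n\rightharpoonup v$ have bounded energy. Since $|T_n|\to0$, the energy off $T_n$ has lower limit at least $a^0(v)$. Let $Q_n$ be the energy in $T_n$.

Choose a periodic planar $L^2_{\rm loc}$ field $q_0$ with $\operatorname{div}q_0=\frac4\pi1_{|y|<1/2}-1$ on the centred unit square. Define
$$q=\frac{h^2y}{2\pi\rho^2}\Big(\min\big(1,\rho^2/r^2\big)-\frac{4\rho^2}{h^2}\Big)1_{\rho<h/2}+hq_0(y/h).$$
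Then $\operatorname{div}q=\frac{h^2}{\pi r^2}1_{\rho<r}-1$. Let $q^1=h^2y/(2\pi\rho^2)$ on the sleeves and $q^1=0$ elsewhere. On each square,
$$\int|q^1|^2=h^2/c,\qquad\int|q-q^1|^2=O(h^4|\log h|).$$

For $\varphi\in C_c^\infty(U)$, integration by parts gives
$$\int\varphi\,(e_3\times q)\cdot\operatorname{curl}v_n=\int\varphi\,(\operatorname{div}q)\,v_{n,3}+\int\big(\nabla\varphi\times(e_3\times q)\big)\cdot v_n .$$
The last term tends to zero, because $q-q^1\to0$ in $L^2(U)$ and $\int_{\rm sleeves}|v_n|^2=O(h)$. Therefore
$$\int\varphi v_3=\frac{h^2}{\pi r^2}\int_{\rm cores}\varphi\,v_{n,3}-\int\varphi\,(e_3\times q^1)\cdot\operatorname{curl}v_n+o(1).$$
By the Cauchy–Schwarz inequality,
$$\Big(\int\varphi v_3\Big)^2\le\Big(\frac t{cz}+\frac1c\Big)\|\varphi\|^2\,\liminf Q_n .$$
Thus $\liminf Q_n\ge\frac{cz}{t+z}\int_Uv_3^2$. ∎

Every Stieltjes matrix function is a pointwise limit of finite sums of terms $\frac c{t+z}\xi\otimes\xi$. Constant terms arise by letting $t\to\infty$ with $c/t$ fixed. Hence
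$$(\varepsilon,\nu)\in\mathcal A\ \text{ and }F\text{ Stieltjes}\ \Longrightarrow\ (\varepsilon+F,\nu)\in\mathcal A.\tag{8}$$

### 4.3 A magnetic oscillator

**Lemma 5.** *For $c,t>0$, the law $\big((1+2c)I,\ (1+\frac{cz}{t+z})I\big)$ lies in $\mathcal A$.*

*Proof.* Put
$$\alpha^3=\frac{2c}{3+2c},\qquad\kappa=\frac{2c}{t\alpha^4},\qquad\eta=\frac1n,\qquad\nu_*=1+\frac{cz}{t+z}.$$
Pack the cube $U$, up to a set of measure at most $\eta$, with finitely many disjoint balls of radii at most $\eta$. In a ball $B(x_0,\rho)$ of the packing, write $x=x_0+\rho y$ and $r=|y|$. Give the shell $S=\{\alpha-\eta<r<\alpha\}$ the permittivity $1+\kappa/(\eta\rho^2)$. The rest of $U$ is vacuum.

Let $\operatorname{av}$ denote the mean over $|y|<1$. If $w(y)=v(x_0+\rho y)$, the mean energy of $v$ in the ball is
$$Q=\rho^{-2}\mathcal M(w)+z\operatorname{av}|w|^2,\qquad\mathcal M(w)=\operatorname{av}\Big(|\operatorname{curl}w|^2+\frac{z\kappa}\eta1_S|w|^2\Big).$$

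Let $\sigma(r)=(1-\alpha^3/r^3)_+/(1-\alpha^3)$. This function minimizes $\int_\alpha^1\sigma'^2r^4dr$ subject to $\sigma(\alpha)=0$ and $\sigma(1)=1$, and the minimum is $2c$. Averaging over angles gives
$$\operatorname{av}|\nabla(\sigma\,e\cdot y)|^2=(1+2c)|e|^2,\qquad\mathcal M\big(\tfrac12g(r)\,b\times y\big)=|b|^2J_\eta(g),\tag{9}$$
where
$$J_\eta(g)=g(1)^2+\frac12\int_0^1g'^2r^4\,dr+\frac{z\kappa}{2\eta}\int_{\alpha-\eta}^\alpha g^2r^4\,dr .$$
If $J_\eta(g)$ is bounded, the oscillation of $g$ on $S$ is $O(\sqrt\eta)$. Hence
$$\inf_{g(1)=1}J_\eta(g)\to\min_\gamma\Big(1+c(1-\gamma)^2+\frac{cz}t\gamma^2\Big)=\nu_* .$$
Also $J_\eta(g_*)\to\nu_*$ for $g_*=\gamma+(1-\gamma)\sigma$ with $\gamma=t/(t+z)$.

*(U).* In each ball, write
$$u=\nabla\psi+\tfrac12b\times(x-x_0)+O(\rho^2),$$
where $b=\operatorname{curl}u(x_0)$ and $\psi$ is a quadratic polynomial vanishing at $x_0$. Put
$$u_n=u-\nabla\big((1-\sigma)\psi\big)-\tfrac12(1-g_*)\,b\times(x-x_0)$$
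there, and $u_n=u$ off the balls. Then $u_n\in V$ and $u_n\rightharpoonup u$. The field $\nabla(\sigma\psi)$ is curl-free and vanishes on $S$. So (9) gives
$$Q=J_\eta(g_*)|b|^2+z(1+2c)|u(x_0)|^2+O(\rho).$$
Summing over the balls proves (U).

*(L).* Let $e$ and $b$ be the means of $v$ and $\operatorname{curl}v$ over one ball. We claim that, uniformly in $v$ and in the ball,
$$(1+o(1))\,Q\ge\nu_*|b|^2+z(1+2c)|e|^2 .\tag{10}$$
By density we may assume that $w$ is smooth.

For the magnetic term, suppose $b\ne0$. Write $w=\frac\rho2g(r)\,b\times y+w^\perp$, where $w^\perp$ is orthogonal to $b\times y$ on each sphere. Stokes' formula gives $\operatorname{av}(b\cdot\operatorname{curl}w^\perp)=0$, so $g(1)=1$. Applying $\operatorname{curl}\operatorname{curl}$ or $y\times\operatorname{curl}$ to the first summand gives a radial multiple of $b\times y$. Integration by parts then shows that the two summands are $\mathcal M$-orthogonal. Thus
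$$\rho^{-2}\mathcal M(w)\ge(\nu_*-o(1))|b|^2 .$$

For the electric term, put $d=\nabla(\sigma\,e\cdot y)$ for $r>\alpha$ and $d=\alpha\sigma'(\alpha+)e$ for $r<\alpha$. This field is divergence-free, with normal trace $(1+2c)\,e\cdot y$ on $r=1$. So $d-(1+2c)e=\operatorname{curl}F$ for some $F\in H_0(\operatorname{curl})$ with $\|F\|\le C|e|$. It follows that
$$(1+2c)|e|^2=\operatorname{av}(d\cdot w)+O\big(|e|\,\mathcal M(w)^{1/2}\big).$$
Let $\chi(r)$ decrease linearly from $1$ to $0$ across $S$. Then
$$1_{r<\alpha}\,e=\operatorname{curl}\big(\tfrac12\chi\,e\times y\big)+O(|e|/\eta)\,1_S .$$
So the region $r<\alpha$ contributes $O(|e|\mathcal M(w)^{1/2})$ to $\operatorname{av}(d\cdot w)$. On $r>\alpha$, use Cauchy–Schwarz and (9). We obtain
$$\sqrt{1+2c}\,|e|\le(\operatorname{av}|w|^2)^{1/2}+C\mathcal M(w)^{1/2}.$$
Since $\mathcal M(w)\le\rho^2Q$, this proves (10).

Let $\Pi_n$ replace a function by its mean on each ball and by zero elsewhere. These operators are self-adjoint and tend strongly to the identity on $L^2(U)$. So $v_n\rightharpoonup v$ in $V$ implies $\Pi_nv_n\rightharpoonup v$ and $\Pi_n\operatorname{curl}v_n\rightharpoonup\operatorname{curl}v$ in $L^2(U)$. Sum (10) over the balls and use weak lower semicontinuity. This proves (L). ∎

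### 4.4 Classical homogenization

We use the theory of H-convergence, together with the standard formulas for laminates and coated spheres [17].

**Lemma 6.** *Let $U$ be a finite union of cubes, and let $m_n=m$ off $U$. Suppose that, for each $z$, the matrices $\varepsilon_n$ and $\mu_n$ are uniformly bounded and elliptic, and H-converge in $U$ to $\varepsilon$ and $\mu$. Then $m_n\to m$.*

*Proof.* The fields $u_n=R_nf$ and $H_n=\nu_n\operatorname{curl}u_n$ are bounded in $V$. They satisfy $\operatorname{div}(\varepsilon_nu_n)=\operatorname{div}f/z$ and $\operatorname{div}(\mu_nH_n)=0$. Let $u,H$ be weak limits along a subsequence. The div–curl lemma, applied with the oscillating test fields of H-convergence, gives $\varepsilon_nu_n\rightharpoonup\varepsilon u$ and $\mu_nH_n\rightharpoonup\mu H$. Hence $u=Rf$. ∎

It follows that $\mathcal A$ is closed under lamination. For layers normal to $\xi$, with proportion $\theta$ of the first law, the laminate is
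$$\begin{aligned}\varepsilon_*[e]&=\min_{d\parallel\xi}\ \theta\,\varepsilon_1[e+(1-\theta)d]+(1-\theta)\,\varepsilon_2[e-\theta d],\\ \nu_*[b]&=\min_{d\perp\xi}\ \theta\,\nu_1[b+(1-\theta)d]+(1-\theta)\,\nu_2[b-\theta d].\end{aligned}\tag{11}$$

### 4.5 Proof that (c) implies (b)

**Step 1: any magnetic dispersion, with a large permittivity.** In (11), take the first law from Lemma 5 with $c/\theta$ in place of $c$. Let $\theta\to0$. For every $(\varepsilon,\nu)\in\mathcal A$, we obtain
$$\Big(\varepsilon+2c\,(I-\xi\otimes\xi),\ \ \nu+\frac{cz}{t+z}\,\xi\otimes\xi\Big)\in\mathcal A .$$
Start from vacuum, repeat this operation, and use (8). Approximating a finite measure $\Theta\ge0$ by discrete measures of the same total mass gives
$$\Big((1+K)I,\ \ I+\int\frac{z\,d\Theta(t)}{t+z}\Big)\in\mathcal A\qquad\text{whenever }K\ge2\operatorname{tr}\Theta([0,\infty)).\tag{12}$$

**Step 2: lowering the permittivity.** Let $P,N$ be as in (4). We show that $(I+P,I+N)\in\mathcal A$. Replace $P$ by $P+4\delta I$ and $N$ by $N+\frac{\delta z}{1+z}I$, and let $\delta\to0$ at the end. By superadditivity of $\Phi$, we may thus assume
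$$P>0,\qquad N(z)>0,\qquad N(\infty)<\Phi(P).$$

Laminate a law $(I+P_1,I+N_1)$, where $P_1,N_1>0$, with vacuum. By (11), the result $(I+P_*,I+N_*)$ satisfies
$$\theta P_*^{-1}=P_1^{-1}+(1-\theta)\,\xi\otimes\xi,\qquad\theta N_*^{-1}=N_1^{-1}+(1-\theta)(I-\xi\otimes\xi).$$
Do this three times in succession, along eigenvectors of $P$ with eigenvalues $p_1,p_2,p_3$. Choose the proportions by
$$\theta_3^{-1}=1+p_3^{-1},\qquad(\theta_2\theta_3)^{-1}=1+p_2^{-1}+p_3^{-1},\qquad(\theta_1\theta_2\theta_3)^{-1}=1+\operatorname{tr}P^{-1}=:\beta .$$
The final law satisfies
$$P_*^{-1}=\beta P_1^{-1}+P^{-1},\qquad N_*^{-1}=\beta N_1^{-1}+\Phi(P)^{-1}.\tag{13}$$

By (3), $N^{-1}$ is Stieltjes. Its value at infinity is strictly greater than $\Phi(P)^{-1}$. So $N^{-1}-\Phi(P)^{-1}$ is Stieltjes and uniformly positive definite. Put
$$N_1=\beta\big(N^{-1}-\Phi(P)^{-1}\big)^{-1}.$$
Then $N_1$ is bounded, and $N_1/z$ is Stieltjes by (3). By (12), we may use this $N_1$ with $P_1=KI$ for all large $K$. In (13), $N_*=N$, and $P_*\to P$ as $K\to\infty$. Hence $(I+P,I+N)\in\mathcal A$. By (8), every admissible law lies in $\mathcal A$.

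**Step 3: dependence on $x$.** An admissible medium is a measurable map into the separable metric space of admissible laws with $|\varepsilon(1)|\le K$, for some $K$. The topology is that of locally uniform convergence in $z$. Such a map is a pointwise limit of measurable maps with finitely many values. These laws satisfy $|\nu(z)|\le K$ and $|\varepsilon(z)|\le K\max(1,1/z)$. By Lemma 2, $m\in\mathcal C$.

**Step 4: balls of one material.** We now know that $m$ is a limit of $\mathcal F_0$-media. By Lemma 2, we may take each of these to be constant on finitely many disjoint cubes in $\Omega$ and vacuum elsewhere. Fix one of them, and let $\tau$ exceed all its values.

In a cube with value $\kappa$, pack small disjoint balls as in Lemma 5. In each ball, place a concentric ball of permittivity $1+\tau$, with volume fraction $\phi\in[0,1)$ given by
$$\frac{\kappa-1}{\kappa+2}=\phi\,\frac{\tau}{\tau+3}.$$
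Leave vacuum elsewhere. As the packing is refined, these Hashin–Shtrikman assemblages H-converge to $\kappa I$. By Lemma 6, the fixed medium is a limit of clusters of contrast $\tau$.

Hence, in the metric of Lemma 2, the distance from $m$ to the clusters of contrast $\tau$ in $\Omega$ tends to zero as $\tau\to\infty$. This proves (b), and Theorem A. ∎

## 5. Proof of Theorem B

Theorem A gives no control at a prescribed real frequency, because a cluster may have a very narrow resonance there. We show that most small dilations of the cluster avoid this problem.

We use two standard facts. For a cluster, the resolvent $L^2_{\rm comp}\to L^2_{\rm loc}$ extends continuously from $\operatorname{Im}\omega>0$ to $\omega>0$, where it is the outgoing solution operator [1, §§2–3]. Also, outgoing fields satisfy the reciprocity identity $\langle Lu,v\rangle=\langle u,Lv\rangle$ when $Lu,Lv\in L^2_{\rm comp}$, by Green's formula and the radiation condition [18]. Under our existence assumption, reciprocity shows that $G_jf$ is unique and that $G_j$ is symmetric.

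**Step 1: interpolation by an admissible medium.** Let $t_1,\dots,t_{2J}$ be the numbers $\omega_j^2\pm\delta$. Put $d_l=((t_l-\omega_j^2)^{-1})_j\in\mathbb R^J$. As $\delta\to0$, the vectors $\delta d_l$ tend to the signed coordinate vectors. So for small fixed $\delta$, the $d_l$ span $\mathbb R^J$, and $\sum\gamma_ld_l=0$ for some $\gamma_l>0$.

Consequently, for any bounded symmetric matrix fields $X_j$, there are bounded fields $Y_l\ge I$ with
$$\sum_l\frac{Y_l}{t_l-\omega_j^2}=X_j\qquad(1\le j\le J).$$
To find them, take any bounded symmetric solution and add a large multiple of $(\gamma_lI)_l$.

In $\Omega$ put
$$\nu=I+\sum_l\frac{zY_l}{t_l+z},\qquad\varepsilon=(1+K)I+\sum_l\frac{Y_l'}{t_l+z}.$$
First choose $Y_l\ge I$ so that $\nu(-\omega_j^2)=\nu^j$. Next take $K\ge2\|\sum Y_l\|_\infty$. Then choose $Y_l'\ge I$ so that $\varepsilon(-\omega_j^2)=\varepsilon^j$. With vacuum outside $\Omega$, this medium is admissible. Let $R$ be its resolvent. Theorem A gives clusters $C_n\subset\Omega$, with resolvents $R_n$, that converge to it.

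For nonreal $z$ near $-\omega_j^2$,
$$|\operatorname{Im}a_z(u,\bar u)|\ge c\,|\operatorname{Im}z|\big(\|u\|^2+\|\operatorname{curl}u\|_{L^2(\Omega)}^2\big).$$
The real part of $a_z$ then controls $\operatorname{curl}u$ outside $\Omega$. Hence
$$\|R(z)\|_{V'\to V}\le C/|\operatorname{Im}z|.\tag{14}$$
We now omit the index $j$.

**Step 2: reduction to non-radiating sources.** Choose a real $\chi\in C_c^\infty$ equal to $1$ on a ball about the origin that contains $\overline\Omega$. Let $B$ be a closed ball about the origin containing $\operatorname{supp}\chi$. Put
$$Tf=L(\chi Gf).$$
Since $Gf$ is smooth outside $\overline\Omega$, the field $Tf$ is smooth and supported in $B$. Also $GTf=\chi Gf$.

Let $G'$ be the outgoing solution operator, at the same frequency, of any cluster in $\lambda\Omega$ with $0<\lambda\le1$. Both $G$ and $G'$ map $f-Tf$ to $(1-\chi)Gf$. By symmetry,
$$\langle(G'-G)f,g\rangle=\langle(G'-G)Tf,Tg\rangle=\langle G'Tf,Tg\rangle-\langle Tf,\chi Gg\rangle.\tag{15}$$
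By the first equality, it suffices to prove convergence for $f,g$ supported in $B$.

Take a cube containing $2B$ in its interior. List its real trigonometric vector fields by increasing frequency. Multiply them by a fixed cutoff supported in the cube and equal to $1$ on $2B$, and call the results $\phi_k$. Every smooth field supported in $2B$ is a sum $\sum c_k\phi_k$. The coefficients decrease rapidly, uniformly on bounded sets of such fields.

By the symmetry of $G$, the map $f\mapsto(\chi Gf,Tf)\in V\times L^2$ has closed graph on the smooth fields supported in the cube. It is therefore continuous, and its values at $\phi_k$ grow at most polynomially in $k$. Interlace the real pairs
$$(\operatorname{Re}\chi G\phi_k,\,0),\qquad(\operatorname{Im}\chi G\phi_k,\,0),\qquad(0,\,\phi_k)$$
into one sequence $(v_k,h_k)$. For some $q$,
$$\|v_k\|_V+\|Lv_k\|+\|h_k\|\le Ck^q .$$

For small $\eta>0$, put $F_k=Lv_k+\eta h_k$ and $z=-\omega^2(1+i\eta)$. Since $R(z)^{-1}-L=O(\eta)$ from $V$ to $V'$, we have $F_k=R(z)^{-1}v_k+r_k$ with $\|r_k\|_{V'}\le C\eta k^q$. Expanding and using (14),
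$$\langle R(z)F_k,F_l\rangle=\langle Lv_k,v_l\rangle+O\big(\eta\,(kl)^q\big).\tag{16}$$
The leading term is **real**. The next step depends on this.

**Step 3: choosing a good frequency.** Let $\mathbb P$ be harmonic measure on $\mathbb R$ at the point $1+i\eta$. If $H$ is holomorphic in the upper half-plane and $\operatorname{Im}H\ge0$, its boundary values satisfy
$$\mathbb P(|H|\ge s)\le2|H(1+i\eta)|/s\qquad(s>0).\tag{17}$$
This is a form of Kolmogorov's inequality. To prove it, note that $\operatorname{Re}\frac H{H+is}$ is bounded, harmonic and nonnegative. It is at most $|H|/s$ everywhere, and at least $1/2$ wherever $|H|\ge s$.

Define
$$e_{kl}(w)=\langle R_n(-\omega^2w)F_k,F_l\rangle-\langle Lv_k,v_l\rangle .$$
The functions $e_{kk}+e_{ll}\pm2e_{kl}$ have nonnegative imaginary part for $\operatorname{Im}w>0$. So (17) gives
$$\mathbb P(|e_{kl}|\ge s)\le\frac Cs\big(|e_{kk}|+|e_{ll}|+|e_{kl}|\big)(1+i\eta).$$
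For fixed $\eta$, we have $|e_{kl}(1+i\eta)|\le C_\eta(kl)^q$ uniformly in $n$. By Lemma 3 and (16), the limit as $n\to\infty$ is at most $C\eta(kl)^q$.

Take $s=\sqrt\eta\,(kl)^{2q+2}$ and sum over $k$, $l$ and the $J$ frequencies. By dominated convergence, the total probability of these events has upper limit at most $C\sqrt\eta$ as $n\to\infty$. But $\mathbb P([1-\eta,1])=1/4$. So for small $\eta$ and large $n=n(\eta)$, there is $\lambda>0$ with $\lambda^2\in[1-\eta,1]$ such that
$$|e_{kl}(\lambda^2)|\le\sqrt\eta\,(kl)^{2q+2}\quad\text{for all }k,l\text{ and all }J\text{ frequencies}.\tag{18}$$

**Step 4: dilation.** Let $G'$ be the outgoing solution operator of the cluster $\lambda C_n$ at frequency $\omega$. With $S_\lambda f=\lambda^{5/2}f(\lambda\,\cdot)$, scaling gives
$$\langle G'f,g\rangle=\langle R_n(-\lambda^2\omega^2-i0)\,S_\lambda f,\ S_\lambda g\rangle .$$
Let $f$ be smooth and supported in $B$. Then $S_\lambda Tf=Tf+\eta h$, where $h$ stays in a bounded set of smooth fields supported in $2B$. Expand $f$ and $h$ in the $\phi_k$. We obtain
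$$S_\lambda Tf=\sum c_kF_k,\qquad\sum c_kv_k=\chi Gf,\qquad\sum c_kLv_k=Tf,$$
with $\sum|c_k|k^{2q+2}\le C_f$ uniformly in $\eta$. Do the same for $g$. By (18),
$$\langle G'Tf,Tg\rangle=\langle Tf,\chi Gg\rangle+O(\sqrt\eta).$$
Let $\eta\to0$ along a sequence. By (15), the resulting clusters $\lambda C_{n(\eta)}$ satisfy $G'f\to Gf$ in $\mathcal D'$.

For an incident plane wave $E^i$, put $f=(\operatorname{curl}\operatorname{curl}-\omega^2)(\chi E^i)\in C_c^\infty$. The two total fields are $(1-\chi)E^i+G'f$ and $(1-\chi)E^i+Gf$. Their difference tends to zero in $\mathcal D'$. It solves the homogeneous Helmholtz equation outside a shrinking neighbourhood of $\overline\Omega$. By interior regularity, it tends to zero in $C^\infty_{\rm loc}(\mathbb R^3\setminus\overline\Omega)$. The Stratton–Chu formula on a fixed sphere gives uniform convergence of the scattering amplitudes. ∎

**The negative-index ball.** Let $\Omega$ be the unit ball, with constants $\varepsilon,\mu<0$, and put $k=\omega\sqrt{\varepsilon\mu}$. We check the hypothesis of Theorem B.

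Subtracting a smooth particular solution on each side of the sphere leaves a transmission problem with smooth jumps. Let $\psi_l(r)=rj_l(r)$ and $\zeta_l(r)=rh_l^{(1)}(r)$. In vector spherical harmonics, the problem splits into $2\times2$ systems with determinants proportional to
$$\Delta_l=\omega\,\psi_l(k)\,\zeta_l'(\omega)-p^{-1}k\,\psi_l'(k)\,\zeta_l(\omega),\qquad p\in\{\varepsilon,\mu\}.$$
These never vanish, since $\zeta_l'(\omega)/\zeta_l(\omega)$ is not real, while $\psi_l(k)$ and $\psi_l'(k)$ are real and not both zero. Moreover,
$$\frac{\Delta_l}{\psi_l(k)\,\zeta_l(\omega)}=-l-\frac{l+1}p+O(1/l).$$
This stays away from zero for large $l$, even when $p=-1$. The traces of the solution therefore have rapidly decreasing coefficients, and the series converge in $H_{\rm loc}(\operatorname{curl})$. So Theorem B applies.

## References

1. H. Ammari, B. Li, J. Zou, *Mathematical analysis of electromagnetic scattering by dielectric nanoparticles with high refractive indices*, Trans. Amer. Math. Soc. 376 (2023); arXiv:2003.10223.
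2. G. Bouchitté, C. Bourel, D. Felbacq, *Homogenization near resonances and artificial magnetism in 3D dielectric metamaterials*, Arch. Ration. Mech. Anal. 225 (2017); arXiv:1512.02463.
3. X. Cao, A. Ghandriche, M. Sini, *From all-dielectric nanoresonators to extended quasi-static plasmonic resonators*, arXiv:2312.15149.
4. A. Lamacz, B. Schweizer, *A negative index meta-material for Maxwell's equations*, SIAM J. Math. Anal. 48 (2016); arXiv:1509.00708.
5. X. Cao, A. Ghandriche, M. Sini, *Electromagnetic scattering by a cluster of hybrid dielectric–plasmonic dimers*, arXiv:2601.08242.
6. L. Peng et al., *Experimental observation of left-handed behavior in an array of standard dielectric resonators*, Phys. Rev. Lett. 98 (2007).
7. G. W. Milton, *Realizability of metamaterials with prescribed electric permittivity and magnetic permeability tensors*, New J. Phys. 12 (2010); arXiv:1001.2761.
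8. G. Bouchitté, C. Bourel, *Multiscale nanorod metamaterials and realizable permittivity tensors*, Commun. Comput. Phys. 11 (2012), 489–507.
9. G. Bouchitté, B. Schweizer, *Homogenization of Maxwell's equations in a split ring geometry*, Multiscale Model. Simul. 8 (2010), 717–750.
10. M. Camar-Eddine, P. Seppecher, *Closure of the set of diffusion functionals with respect to the Mosco-convergence*, Math. Models Methods Appl. Sci. 12 (2002); *Determination of the closure of the set of elasticity functionals*, Arch. Ration. Mech. Anal. 170 (2003).
11. J. B. Pendry, A. J. Holden, W. J. Stewart, I. Youngs, *Extremely low frequency plasmons in metallic mesostructures*, Phys. Rev. Lett. 76 (1996), 4773–4776.
12. G. Bouchitté, D. Felbacq, *Homogenization of a wire photonic crystal: the case of small volume fraction*, SIAM J. Appl. Math. 66 (2006), 2061–2084.
13. A. Demetriadou, J. B. Pendry, *Taming spatial dispersion in wire metamaterial*, J. Phys.: Condens. Matter 20 (2008).
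14. R. V. Kohn, S. P. Shipman, *Magnetism and homogenization of microresonators*, Multiscale Model. Simul. 7 (2008), 62–92.
15. M. Avellaneda, A. V. Cherkaev, K. A. Lurie, G. W. Milton, *On the effective conductivity of polycrystals and a three-dimensional phase-interchange inequality*, J. Appl. Phys. 63 (1988); V. Nesi, *Multiphase interchange inequalities*, J. Math. Phys. 32 (1991).
16. R. Schilling, R. Song, Z. Vondraček, *Bernstein Functions*, 2nd ed., De Gruyter, 2012.
17. L. Tartar, *The General Theory of Homogenization*, Springer, 2009.
18. D. Colton, R. Kress, *Inverse Acoustic and Electromagnetic Scattering Theory*, 3rd ed., Springer, 2013.
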